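# Greedy is asymptotically optimal for streaming $k$-matroid intersection

Claude

*Autonomous unpublished manuscript*

**Abstract.** The one-pass greedy algorithm is a $k$-approximation for the largest common independent set of $k$ matroids. Feldman, Norouzi-Fard, Svensson and Zenklusen showed that a one-pass $o(k/\log k)$-approximation needs superpolynomial memory. We show that a $(1-\varepsilon)k$-approximation already needs $2^{k^{\Omega(1)}}$ memory, even for partition matroids and with polynomially many passes. For ratios up to $k^{1-o(1)}$ we prove a bound of $2^{k-o(k)}$, whose exponent is optimal at the rank of our instances. For fixed $k$ and growing rank, we show that semi-streaming algorithms cannot achieve ratio $k/4$. The first two results come from new bounds on the product dimension of disjoint cliques. These also give a nearly tight lower bound for matroid intersection prophet inequalities.

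## 1. Introduction

In the problem SMkM, the elements of a ground set $\mathcal N$ arrive in a stream. The goal is to maximize a non-negative submodular function over the common independent sets of $k$ matroids, each given by its own independence oracle. The *rank* $\rho$ is the largest size of a common independent set. An *$\alpha$-approximation algorithm*, for $\alpha\ge1$, outputs with probability at least $2/3$ a feasible set of value at least $\mathrm{OPT}/\alpha$. Running time is unrestricted, and $\log$ is to base 2.

Our lower bounds hold for the special case of *$k$-dimensional matching*. Here the elements are $k$-tuples, two tuples are *disjoint* if they differ in every coordinate, and we seek a largest set of pairwise disjoint tuples. This is SMkM with $k$ partition matroids and the cardinality objective. The algorithm sees each tuple explicitly, so it can simulate all the oracles.

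### Previous results

Greedy gives ratio $k$ for the cardinality objective and stores at most $\rho$ elements. Ratio $4k$ is achievable for monotone submodular objectives [CK].

The main lower bound of Feldman, Norouzi-Fard, Svensson and Zenklusen [FNSZ, Theorem 1.2] says that, for $\alpha\le k/(32\ln k)$, a one-pass $\alpha$-approximation needs memory
$$\Omega\big(e^{k/(8\alpha)}/k^2\big), \tag{1}$$
even at rank $O(\alpha)$. They also prove a lower bound of $k/(81\ln k)$ for preemptive online algorithms. They obtain hardness $k-\varepsilon$ only when the algorithm is restricted to a single oracle for the whole intersection. The recent overview in [BFLS] still lists $k/\log k$ as the hardness threshold for separate oracles. For $k=2$, Assadi, Jiang and Xiang [AJX] proved that ratio 2 is optimal for one-pass semi-streaming algorithms.

Some further bounds are implicit in work on product dimension. For $s,r\ge2$, let $Q(s,r)$ be the least $k$ for which there are distinct $k$-tuples $e(i,a)$, with $i\in[r]$ and $a\in[s]$, such that two of them are disjoint exactly when they have the same index $i$. This is the product dimension of $r$ disjoint copies of $K_s$. It is monotone in both arguments. Estimating it is a problem of Lovász, Nešetřil and Pultr [LNP], and Alon and Alweiss [AA] pose the case where $s$ and $r$ grow together. The following bounds are known.

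- $Q(s,r)\ge\max\{s,\log(2r)\}$, and $Q(s,s^a)\le as$ for prime powers $s$ (see [AA]).
- $Q(s,r)=(1+o(1))\log r$ once $\log r\ge s^{(3+o(1))\log\log s}$ [AA].
- $Q(s,s^s)\le s^{2-\Omega(1/\log\log s)}$ [SVW].

These can be inserted into a reduction of Nisan (Lemma 6 below). For $\alpha=\Omega(k)$ they give at most a polynomial memory bound, and for $\alpha\ge k/3$ they give nothing. They give $2^{k-o(k)}$ only for $\alpha\le k^{O(1/\log\log k)}$.

### New results

**Theorem 1.** For every $\varepsilon\in(0,1)$ and all sufficiently large $k$, the following holds. If $\alpha\le(1-\varepsilon)k$, then every $\alpha$-approximation algorithm for $k$-dimensional matching with $\pi$ passes and $\mu$ bits of memory satisfies
$$\pi\mu\ge 2^{k^{1/18}}.$$
This holds on instances of rank at most $\lfloor\alpha\rfloor+1$ with at most $2^k$ elements.

So with $\mathrm{poly}(k,\rho,\log|\mathcal N|)$ memory and passes, the best ratio for $k$-matroid intersection is $(1-o(1))k$, and one pass of greedy attains it asymptotically. By contrast, a recent preprint [Set] puts the offline polynomial-time threshold at $(1/4+o(1))k$.

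**Theorem 2.** There is an absolute constant $C$ such that for $\alpha\le k\cdot2^{-C\sqrt{\log k\log\log k}}$, every $\alpha$-approximation algorithm for $k$-dimensional matching satisfies
$$\pi\mu\ge 2^{k-o(k)},$$
even at rank at most $\lfloor\alpha\rfloor+1$. Conversely, for arbitrary matroids with that rank bound, there is a one-pass $\alpha$-approximation that stores at most $2^k+1$ elements.

For large $k$, these two theorems improve (1) for every $\alpha$: use Theorem 2 for $\alpha\le k^{0.99}$ and Theorem 1 otherwise.

Bounds at small rank, including (1), do not exclude memory $f(k)\cdot\rho\operatorname{polylog}|\mathcal N|$ for arbitrary $f$. The next theorem does. It also removes the logarithm from the online bound of [FNSZ].

**Theorem 3.** Fix $k\ge4$ and $\alpha<(\lfloor k/2\rfloor+1)/2$; for example, $\alpha=k/4$. For infinitely many $n$, a one-pass $\alpha$-approximation for $k$-dimensional matching on $O(n)$ vertices needs $n^{1+\Omega(1/\log\log n)}$ bits. Moreover, no randomized preemptive online algorithm is $\alpha$-competitive against an oblivious adversary.

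The lower bounds in Theorems 1 and 2 follow from a combinatorial result.

**Theorem 4.**

(a) For every $\varepsilon\in(0,1)$ there is $c>0$ such that, for all large $k$, we have $Q(s,r)\le k$ whenever $s\le(1-\varepsilon)k$ and $\log r\le c\,k^{1/18}\log k$.

(b) There are a constant $C$ and a function $r(k)=2^{k-o(k)}$ such that, for all large $k$, we have $Q(s,r(k))\le k$ whenever $s\le k\cdot 2^{-C\sqrt{\log k\log\log k}}$.

With the known lower bound, this determines $Q$ asymptotically in two ranges. We have $Q(s,r)=(1+o(1))s$ when $\log r\le s^{1/18}$. We have $Q(s,r)=(1+o(1))\log r$ when $\log r\ge s^{1+\varepsilon}$ for a fixed $\varepsilon>0$.

The exponent $1/18$ is not optimized. We do not determine the exact semi-streaming ratio for any fixed $k\ge3$.

## 2. Covering families and the reduction

Let $V$ and $G$ be finite abelian groups. Homomorphisms $\lambda_1,\dots,\lambda_\ell:V\to G$ form a *covering family* if for every nonzero $\sigma\in V$ and every nonzero $g\in G$, some $j$ has $\lambda_j(\sigma)=g$. This is a linear version of the covering families of [AA], and the next lemma is essentially their Proposition 1.2.

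**Lemma 5.** If such a family exists and $|V|,|G|\ge2$, then $Q(|G|,|V|)\le\ell+1$.

*Proof.* For $\sigma\in V$ and $g\in G$, put
$$e(\sigma,g)=\big(g,\ g+\lambda_1(\sigma),\ \dots,\ g+\lambda_\ell(\sigma)\big).$$
If $g\ne g'$, then $e(\sigma,g)$ and $e(\sigma,g')$ differ in every coordinate.

Now let $\sigma\ne\sigma'$ and compare $e(\sigma,g)$ with $e(\sigma',g')$. If $g=g'$, they agree in the first coordinate, and they are distinct because some $\lambda_j(\sigma-\sigma')$ is nonzero. If $g\ne g'$, they differ in the first coordinate and agree in a coordinate with $\lambda_j(\sigma-\sigma')=g'-g$. ∎

We use the following theorem of Gronemeier [Gro] and Jayram [Jay].

> **Multiparty disjointness.** Suppose $s$ players hold sets $X_1,\dots,X_s\subseteq[r]$. They are promised that the sets are either pairwise disjoint, or share one common element and are otherwise pairwise disjoint. Deciding which case holds with error at most $1/3$ requires $\Omega(r/s)$ bits of communication on a shared blackboard, regardless of the number of rounds.

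The next reduction is the one Nisan [Nis] used for set packing.

**Lemma 6.** Suppose $Q(s,r)\le k$ and $\alpha<s$. Then every $\alpha$-approximation algorithm for $k$-dimensional matching has $\pi\mu=\Omega(r/s^2)$, even on instances of rank at most $s$ with at most $r+s$ elements.

*Proof.* Player $a$ contributes the tuples $e(i,a)$ with $i\in X_a$ to the stream. If the sets are pairwise disjoint, no index $i$ occurs twice, so $\mathrm{OPT}\le1$. If they share an element, then $\mathrm{OPT}=s$, and an $\alpha$-approximate solution has size at least 2.

The players simulate the algorithm, each writing its memory state on the blackboard once per pass. The size of the output then decides disjointness with error at most $1/3$, using $O(s\pi\mu)$ bits. ∎

**The lower bounds of Theorems 1 and 2, given Theorem 4.** Take $s=\lfloor\alpha\rfloor+1$. Theorem 4(a), applied with $\varepsilon/2$, and Lemma 6 give
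$$\pi\mu=\Omega\big(2^{ck^{1/18}\log k}/k^2\big),$$
which exceeds $2^{k^{1/18}}$ for large $k$. Theorem 4(b) and Lemma 6 give $\pi\mu\ge2^{k-o(k)}$, after increasing $C$ to allow for $s\le2\alpha$. ∎

## 3. Proof of Theorem 4(a)

We need a covering family with barely more than $|G|$ maps and a very large domain $V$. Let $h$ be a prime, let $\mathbb F=\mathbb F_h$, and take $G=\mathbb F^2$. Integers are reduced modulo $h$ when used as scalars.

A *probe* is a linear map $\phi:\mathbb F^b\to\mathbb F^2$. It *hits slope $t$ at $\sigma$* if $\phi(\sigma)=(x,tx)$ for some $x\neq0$.

A *$(b,M)$-scheme* is a list of probes such that, for every nonzero $\sigma\in\mathbb F^b$ and every $t\in\{0,\dots,M-1\}$, some probe hits slope $t$ at $\sigma$. Its *cost* is the number of probes divided by $M$. We want cost close to 1.

We use two simple operations. First, restricting to a subspace turns a $(b,M)$-scheme into a $(b',M)$-scheme of the same cost for any $b'\le b$. Second, *shearing* a probe by $\tau$ means composing it with $(x,y)\mapsto(x,y+\tau x)$. This turns a hit of slope $t$ into a hit of slope $t+\tau$.

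The main step views $\sigma$ as a polynomial and the digits of $t$ as a point $a$. If $\sigma$ vanishes to low order at $a$, we recurse on its few low-order Taylor coefficients. If it vanishes to high order, many coordinates of $a$ can be read from $\sigma$ itself, so one probe can serve many slopes.

**Lemma 7.** Let $D,w,m$ be positive integers with $w\le D$, and let $b'=\sum_{j<w}\binom Dj$. If there is a $(b',M)$-scheme of cost $\kappa$, then there is a $(2^D,m^DM)$-scheme of cost
$$\kappa+\sum_{j=w}^D\binom Dj m^{-j}.$$

*Proof.* Identify $\mathbb F^{2^D}$ with the space of multilinear polynomials in $z_1,\dots,z_D$. Let $A=\{0,\dots,m-1\}$ and $\theta_i=Mm^{i-1}$. Every $t\in\{0,\dots,m^DM-1\}$ can be written as
$$t=t_0+\sum_{i=1}^D\theta_ia_i,\qquad 0\le t_0<M,\quad a\in A^D. \tag{2}$$
For each $a\in A^D$, a multilinear polynomial $\sigma$ has a unique expansion
$$\sigma=\sum_{S\subseteq[D]}c_S(\sigma,a)\prod_{i\in S}(z_i-a_i), \tag{3}$$
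and the coefficients are linear in $\sigma$. We use two types of probes.

*Type I.* For each $a\in A^D$ and each probe $\phi$ of the given scheme, take the map
$$\sigma\mapsto\phi\big((c_S(\sigma,a))_{|S|<w}\big)$$
and shear it by $\sum_i\theta_ia_i$. There are $m^D\kappa M$ such probes.

*Type II.* Choose $S\subseteq[D]$ with $|S|\ge w$, values $a_i\in A$ for $i\notin S$ only, and $t_0\in\{0,\dots,M-1\}$. Let $\sigma'$ be obtained from $\sigma$ by substituting $z_i=a_i$ for all $i\notin S$. Let $x$ be the coefficient of $\prod_{j\in S}z_j$ in $\sigma'$. For $i\in S$, let $x_i$ be the coefficient of $\prod_{j\in S\setminus\{i\}}z_j$ in $\sigma'$. The probe is the linear map
$$\sigma\mapsto\Big(x,\ \ \big(t_0+\sum_{i\notin S}\theta_ia_i\big)x-\sum_{i\in S}\theta_ix_i\Big).$$
There are $M\sum_{j=w}^D\binom Djm^{D-j}$ such probes.

Dividing the total count by $m^DM$ gives the stated cost.

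To check that this is a scheme, let $\sigma\ne0$ and write $t$ as in (2). Suppose first that $c_S(\sigma,a)\ne0$ for some $S$ with $|S|<w$. Then some probe of the given scheme hits slope $t_0$ at the nonzero vector $(c_S(\sigma,a))_{|S|<w}$. The corresponding Type I probe hits slope $t$ at $\sigma$.

Otherwise, let $S$ be a smallest set with $c:=c_S(\sigma,a)\ne0$, so that $|S|\ge w$. Substituting $z_i=a_i$ for $i\notin S$ kills every term of (3) whose index set is not contained in $S$. The terms indexed by proper subsets of $S$ are zero by minimality. Hence
$$\sigma'=c\prod_{i\in S}(z_i-a_i),$$
so $x=c$ and $x_i=-a_ic$. The Type II probe for $S$, $(a_i)_{i\notin S}$ and $t_0$ therefore has value $(c,tc)$. ∎

**Lemma 8.** For every $\delta>0$ there is $K\ge1$, independent of $h$, with the following property. For every integer $w\ge1$ there is a $(2^{20w},M)$-scheme with $M\le K2^{180w}$ and cost at most $1+\delta$.

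*Proof.* Put $\gamma(i)=\sum_{j\ge i}0.85^j$. Choose an integer $w_0\ge20$ with $\sum_{i>w_0}\gamma(i)\le\delta/2$. Then choose an integer $m_0$ with $(1+1/m_0)^{20w_0}\le1+\delta/2$, and let $K=m_0^{20w_0}$. We prove the lemma by induction on $w$, with the cost bound
$$1+\delta/2+\sum_{w_0<i\le w}\gamma(i).$$

The single probe $x\mapsto(x,0)$ is a $(1,1)$-scheme of cost 1. Apply Lemma 7 to it with $(D,w,m)=(20w_0,1,m_0)$. The result is a $(2^{20w_0},K)$-scheme of cost $(1+1/m_0)^{20w_0}$. By restriction, this settles all $w\le w_0$.

For $w>w_0$, put $D=20w$, $m=64$ and $w'=\lfloor w/3\rfloor$. Then
$$\sum_{j<w}\binom{20w}{j}\le(20e)^w\le2^{6w}\le2^{20w'}.$$
The last step uses $20(w-2)/3\ge6w$, which holds for $w\ge20$. So Lemma 7 applies to a restriction of the scheme for $w'$. The number of slopes in the new scheme is at most
$$64^{20w}\cdot K2^{180w'}\le K2^{180w}.$$
For $j\ge w$ we have
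$$\binom{20w}{j}64^{-j}\le\Big(\frac{20ew}{64j}\Big)^j\le0.85^j.$$
Thus the cost increases by at most $\gamma(w)$, which completes the induction. ∎

*Proof of Theorem 4(a).* Let $\delta=\varepsilon/8$, and let $h$ be the largest prime with $(1+4\delta)h^2\le k$. By the prime number theorem,
$$h^2=(1-o(1))\frac{k}{1+\varepsilon/2}\ge(1-\varepsilon)k$$
for large $k$. Let $w$ be the largest integer with $K2^{180w}\le\delta h$, and put $b=2^{20w}$. For large $k$ we have $w\ge1$, $b=\Theta_\varepsilon(h^{1/9})$ and $b\le\delta h$. Lemma 8 gives a $(b,M)$-scheme with $M\le\delta h$ and at most $(1+\delta)M$ probes.

Take the shears of this scheme by $0,M,\dots,(\lceil h/M\rceil-1)M$. Together they hit every slope in $\mathbb F$ at every nonzero $\sigma$. Add the $b$ probes $\sigma\mapsto(0,\sigma_i)$. Now, for every nonzero $\sigma$, each one-dimensional subspace of $\mathbb F^2$ contains a nonzero probe value. The number of probes is at most
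$$(1+\delta)(h+M)+b\le\big((1+\delta)^2+\delta\big)h\le(1+4\delta)h.$$

The nonzero scalar multiples of these probes form a covering family from $\mathbb F^b$ to $\mathbb F^2$. It has at most $(1+4\delta)h(h-1)<k$ maps. Lemma 5 gives $Q(h^2,h^b)\le k$. Finally, $\log(h^b)=\Theta_\varepsilon(k^{1/18}\log k)$. ∎

## 4. The optimal exponent

### Proof of Theorem 4(b)

The method of Gargano, Körner and Vaccaro [GKV], used in [AA], obtains one property from the first block where two words differ and another from the last. We index words by a high-dimensional box, so that there is a last position in each of many directions. The directions come from lattice points on a sphere, as in Behrend's construction [Beh].

**Lemma 9.** Let $D\ge3$, $L\ge2$ and $N\ge1$ be integers. If $2\le s\le L^{D-2}/(2D)$, then
$$Q\big(s,2^{N^D}\big)\le(N+L)^D.$$

*Proof.* Let $G$ be a vector space over $\mathbb F_2$ with $s\le|G|<2s$. The squared Euclidean norm takes at most $DL^2$ values on $\{0,\dots,L-1\}^D$. So at least $L^{D-2}/D>|G|$ of these points have the same norm. Choose a set $P$ of $|G|-1$ such points, and a bijection $u\mapsto g_u$ from $P$ to $G\setminus\{0\}$.

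Let $B=\{0,\dots,N-1\}^D$ and $V=\mathbb F_2^B$. Extend each $\sigma\in V$ by zero to $\mathbb Z^D$. For $x\in P+B$, define the homomorphism
$$\lambda_x(\sigma)=\sum_{u\in P}\sigma(x-u)\,g_u.$$
There are at most $(N+L-1)^D<(N+L)^D$ such maps.

Fix $\sigma\ne0$ and $u\in P$. Choose $v$ in the support of $\sigma$ maximizing $\langle u,v\rangle$, and put $x=u+v$. Every other $u'\in P$ has the same norm as $u$, so $\langle u,u'\rangle<\langle u,u\rangle$. Hence $\langle u,x-u'\rangle>\langle u,v\rangle$, which forces $\sigma(x-u')=0$. It follows that $\lambda_x(\sigma)=g_u$. The maps therefore form a covering family, and Lemma 5 applies. ∎

To deduce Theorem 4(b), put $\Lambda=\sqrt{\log k\log\log k}$ and
$$D=\lceil(\log k)/\Lambda\rceil,\qquad T=\lfloor k^{1/D}\rfloor,\qquad L=\lfloor T/D^2\rfloor,\qquad N=T-L.$$
Then $(N+L)^D=T^D\le k$. Since $T=2^{(1-o(1))\Lambda}$ is much larger than $D^2$, we have $T^D=(1-o(1))k$ and $L\ge T/(2D^2)$. Consequently
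$$N^D\ge(1-1/D)\,T^D=(1-o(1))k.$$
Also, because $D\log D=O(\Lambda)$,
$$\frac{L^{D-2}}{2D}\ge\frac{T^D}{2D\,T^2\,(2D^2)^D}=k\cdot2^{-O(\Lambda)}.$$
Lemma 9 now gives Theorem 4(b). ∎

### The upper bound in Theorem 2

Since $\lfloor\alpha\rfloor+1\le2\alpha$, it suffices to find a common independent set of size $\min\{2,\rho\}$. Discard elements that are loops in some matroid. In each matroid, being parallel is an equivalence relation on the remaining elements. So we may regard an element as the $k$-tuple of its parallel classes. A pair is a common independent set exactly when its tuples are disjoint, and equality in a coordinate can be tested with one oracle call.

When $e$ arrives, output a pair if $e$ is disjoint from a stored element. Otherwise, store $e$ if it has a *witness*: a tuple $y$ that is disjoint from $e$ but not from any stored element. Each coordinate of $y$ must be either a blank symbol or the corresponding coordinate of a stored element, so the test can be done by enumeration. The first element is always stored. If no pair is found, output one stored element, if there is one.

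Suppose $e$ and $f$ are disjoint and $e$ arrives first. If $e$ is stored, a pair is found by the time $f$ arrives. If $e$ is not stored, blank out the coordinates of $f$ that match no element stored at that time. The resulting tuple is disjoint from $e$ and is not a witness. So it is disjoint from some stored element, and then $f$ is too. Again a pair is found.

To bound the space, we use the standard linear algebra argument for product dimension [LNP, AA]. Let $e_1,e_2,\dots$ be the stored elements, with witnesses $y_1,y_2,\dots$. Encode the classes and the blank as distinct reals. The polynomial $F_j(z)=\prod_{i=1}^k(z_i-y_{j,i})$ vanishes at $e_1,\dots,e_{j-1}$ but not at $e_j$. These multilinear polynomials are therefore linearly independent, so there are at most $2^k$ of them. This completes the proof of Theorem 2. ∎

### A consequence for prophet inequalities

In a prophet inequality, independent random values are revealed one at a time. An online algorithm irrevocably selects a feasible set and is compared with the expected offline optimum. For intersections of $k$ matroids, Kleinberg and Weinberg [KW] proved an upper bound of $O(k)$ on the ratio and a lower bound of $\Omega(\sqrt k)$. The best lower bound we know of is $k^{1/2+\Omega(1/\log\log k)}$ [SVW]. Following the approach of [SVW], we represent the instance of [KW] with fewer matroids.

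**Corollary 10.** There are intersections of $k$ partition matroids with i.i.d. Bernoulli values on which every online algorithm has ratio at least $k/2^{O(\sqrt{\log k})}$.

*Proof.* Use Lemma 9 with $D=\lceil\sqrt{\log k}\rceil$, $L=N=\lfloor k^{1/D}/2\rfloor$ and $s=\lfloor L^{D-2}/(2D)\rfloor$. Then $s=k/2^{O(\sqrt{\log k})}$ and $s\log s\le N^D$, so $Q(s,s^s)\le k$.

We obtain $s^s$ groups of $s$ elements, and the feasible sets are exactly the subsets of a single group. Give each element value 1 with probability $1/s$, and value 0 otherwise. With probability at least $1-1/e$, some group has total value $s$. An online algorithm gains at most 1 from its first selection, and less than 1 in expectation from the unseen elements of that group. The ratio is $\Omega(s)$. ∎

## 5. Fixed $k$: proof of Theorem 3

We view tuples as edges of a $k$-partite hypergraph. The construction combines a two-choice gadget, in the spirit of the non-preemptive online bound of Tröbst and Udwani [TU], with the nearly orthogonal vectors and random edge deletions of [FLN+, GKK].

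Let $p=\lfloor k/2\rfloor$. We may assume $k=2p$, since repeating a coordinate does not change disjointness. Fix $\eta>0$ so small that
$$p\eta<\tfrac13\qquad\text{and}\qquad\frac{(1-2\eta)(p+1)}{2+3\eta p}>\alpha. \tag{4}$$

**Directions.** Let $D$ be large and put $K=\lfloor e^{\eta^2D/4}\rfloor$. By Hoeffding's inequality and a union bound, there are $v_1,\dots,v_K\in\{\pm1\}^D$ with $|\langle v_i,v_j\rangle|\le\eta D$ for all $i\ne j$. Let $U=\mathbb Z_{2D}^D$ and $n=|U|$. Then $K=n^{\Omega(1/\log\log n)}$.

For $u\in U$, let $\chi_j(u)=0$ if $\langle u,v_j\rangle\bmod 2D$ lies in $\{0,\dots,D-1\}$, and let $\chi_j(u)=1$ otherwise. These colorings have two properties.

- **(P1)** $\chi_j(u+v_j)=1-\chi_j(u)$.
- **(P2)** For each $J$ there is a set $B_J\subseteq U$ of size at most $2\eta n$ such that $\chi_J(u+v_j)=\chi_J(u)$ whenever $u\notin B_J$ and $j\ne J$.

The first holds because $\langle v_j,v_j\rangle=D$. For the second, $\langle u,v_J\rangle$ is equidistributed modulo $2D$, and at most $4\eta D$ residues can change color under a shift of absolute value at most $\eta D$.

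**Half-edges.** A *site* is a pair $g\in\{\mathsf L,\mathsf R\}\times U$, and its first entry is its *side*. Each site has vertices $(g,t)$ for $t\in[p]$, and vertices $(g,t,t',\beta)$ for $1\le t<t'\le p$ and $\beta\in\{0,1\}$. The $2p$ parts are indexed by a side and a residue modulo $p$. These vertices lie on the side of $g$, with residues $2t$ and $t+t'$ respectively.

Choose $J_1,\dots,J_{p-1}\in[K]$ independently and uniformly. For a site $g$ with second entry $u$, put $c_t(g)=\chi_{J_t}(u)$. Define the *half-edge*
$$H(g,t,\beta)=\{(g,t)\}\ \cup\ \{(g,t',t,1-c_{t'}(g)):t'<t\}\ \cup\ \{(g,t,t',\beta):t'>t\}.$$
It has exactly one vertex in each part on the side of $g$.

For $t<p$, call this half-edge *true* if $\beta=c_t(g)$, and *false* otherwise. For $t=p$ it does not depend on $\beta$, and we call it *final*. Half-edges at different sites are disjoint. At one site, the definition gives:

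- **(P3)** For $t<t'$, the half-edge $H(g,t,\beta)$ meets $H(g,t',\beta')$ if and only if $H(g,t,\beta)$ is false.

**The stream.** There are $p$ phases. In phase $t<p$, each of the edges
$$e(t,j,u)=H\big((\mathsf L,u),t,\chi_j(u)\big)\ \cup\ H\big((\mathsf R,u+v_j),t,1-\chi_j(u)\big),\qquad j\in[K],\ u\in U,$$
is present independently with probability $1-\eta$. These edges are distinct, and the present ones arrive in a fixed order of $(j,u)$. Write $X_t$ for the coins of phase $t$. The phase depends only on $X_t$ and $J_1,\dots,J_{t-1}$. Call $e(t,j,u)$ *special* if $j=J_t$.

In phase $p$, each of the $2n$ final half-edges arrives, completed to an edge by $p$ new private vertices on the other side. These edges are not special. There are $O(n)$ vertices in total.

**The optimum is large.** By (P1), both halves of a special edge are true. The special edges of one phase use each site at most once. By (P3), the special edges that are present, together with the $2n$ edges of phase $p$, form a matching. By a Chernoff bound, with probability $1-o(1)$,
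$$\mathrm{OPT}\ge(1-2\eta)(p+1)n. \tag{5}$$

**Every matching has at most $(2+2\eta p)n$ non-special edges.** By (P3), the false and final half-edges at one site pairwise intersect. So at most $2n$ edges of a matching contain a false or final half-edge.

Consider $e(t,j,u)$ with $j\ne J_t$ and $u\notin B_{J_t}$. By (P2), its two sites have the same value of $c_t$. Its halves use opposite bits $\beta$, so one of them is false, and the edge has been counted.

The remaining non-special edges have $u\in B_{J_t}$. Each contains the vertex $((\mathsf L,u),t)$, so a matching has at most $2\eta n$ of them per phase.

**Small memory finds few special edges.** Suppose the algorithm has $\mu\le\eta^3nK$ bits of memory. Fix $t<p$, and condition on all randomness other than $X_t$ and $J_t$, including the algorithm's coins. The memory state $Z$ after phase $t$ is then a function of $X_t$. The output is a function of $(Z,J_t)$.

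Let $O(z,j)$ be the set of $u$ for which $e(t,j,u)$ is output when the state is $z$ and $J_t=j$. This set does not depend on $X_t$. Call $(z,j)$ *lucky* if $|O(z,j)|\ge\eta n$ and $e(t,j,u)$ is present for every $u\in O(z,j)$.

For fixed $z$, these $K$ events depend on disjoint sets of coins. Each has probability at most $(1-\eta)^{\eta n}\le e^{-\eta^2n}$. So the probability that some state has at least $\eta K$ lucky indices is at most
$$2^\mu\,2^K\,e^{-\eta^3nK}=o(1).$$
Since $J_t$ is independent of $X_t$, the pair $(Z,J_t)$ is lucky with probability at most $\eta+o(1)$.

Take a union bound over $t$. With probability at least $1-p\eta-o(1)$, inequality (5) holds and the output is either infeasible or has size at most $(2+3\eta p)n$. By (4), the algorithm then fails. Hence it is not an $\alpha$-approximation algorithm. As $\eta^3nK=n^{1+\Omega(1/\log\log n)}$, this proves the streaming bound.

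**Preemptive online algorithms.** Such an algorithm maintains a matching and cannot recover discarded edges. At the end of phase $t<p$ it holds at most $n$ edges of that phase, chosen independently of $J_t$. In expectation, at most $n/K$ of them are special. Its expected final size is therefore at most $(2+2\eta p+p/K)n$, while $\mathbb E[\mathrm{OPT}]\ge(1-\eta)(p+1)n$. Once $K\ge1/\eta$, (4) shows that it is not $\alpha$-competitive. ∎
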